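\documentclass[leqno, 12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,indentfirst}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Conjugacy classes of words in\\ measure-preserving permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the group of measure-preserving permutations of a standard nonatomic probability space, and let $F$ be a countable nonabelian free group. Assign an aperiodic element of $G$ to each conjugacy class of maximal cyclic subgroups of $F$. We show that there is a single free action of $F$ in which every one of these subgroups acts, up to conjugacy, by the element assigned to it. If the assigned elements are ergodic, then the action can be chosen to have the same orbits as any given free ergodic action of $F$. This extends Dye's theorem from $\Z$ to free groups, and we prove a version of it for free products. It follows that a word represents every element of $G$ if and only if it is not a proper power. We also show that if $f,g \in G$ are aperiodic, then every $h \in G \setminus \{1\}$ has the form $afa^{-1}bgb^{-1}$ with $a,b \in G$.
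\end{abstract}

\section{Introduction}

Let $(X,\mu)$ be a standard nonatomic probability space, and let $G$ be the group of all measure-preserving permutations of $X$, taken modulo null sets. Given words $w_1, w_2, \dots$ and elements $T_1, T_2, \ldots \in G$, when can one substitute elements of $G$ for the letters so that every $w_i$ becomes a conjugate of $T_i$? For the three words $x$, $y$, $xy$, this asks which elements have the form $afa^{-1}bgb^{-1}$, for given $f$ and $g$. For a single word, it asks which values the word takes.

Both special cases have a long history for the symmetric group of a countably infinite set $\Omega$. Droste proved that if $f,g \in \Sym(\Omega)$ each have an infinite cycle, then the product of their conjugacy classes contains all permutations of infinite support (see \cite[Theorem 11]{Mesyan}). Mesyan~\cite{Mesyan}, whose paper is our starting point, extended this to injections, where the only new obstruction is a count of the points missed by the maps. Moran~\cite{Moran} determined the classes whose square is $\Sym(\Omega)$. As for single words, Ore~\cite{Ore} showed that the commutator takes every value in $\Sym(\Omega)$, and Silberger~\cite{Silberger} asked whether each word that is not a proper power does so. This was settled affirmatively by Mycielski, Lyndon, and Dougherty (see~\cite{DM}).

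Constructions such as those of~\cite{Mesyan} use the fact that new points can be inserted into an infinite cycle without changing its conjugacy class. This fails in $G$. The {\em aperiodic} elements of $G$, those whose cycles are almost all infinite, fall into continuum many classes, and even for ergodic elements the conjugacy relation is not Borel~\cite{FRW}. The factorization theorems for $G$ that we know of, due to Fathi~\cite{Fathi}, Ryzhikov~\cite{Ry85, Ry93}, and Miller~\cite{Miller}, deal mainly with commutators and with products of periodic elements. A related line of work concerns actions that have the same orbits. Dye's theorem~\cite{Dye} says that the orbits of an ergodic element of $G$ are also those of a conjugate of any other ergodic element. Together with a theorem of Miller and Tserunyan~\cite{MT}, it allows one to prescribe ergodic classes for the {\em generators} in a free ergodic action of a free group, without changing the orbits. Bowen~\cite{Bowen} showed that the orbit equivalence class of such an action is weakly dense, which gives approximate control over longer words. To our knowledge, no exact result for arbitrary aperiodic $T_i$ was available, even for the words $x$, $y$, $xy$.

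We show that for aperiodic $T_i$ there are no obstructions beyond the evident ones, even if all words are considered at once. Namely, in a free action of a nonabelian free group the isomorphism types of the maximal cyclic subgroups, one from each conjugacy class, can be chosen arbitrarily and independently. If the chosen types are ergodic, this can be done while keeping the orbits of any given free ergodic action (Corollary~\ref{free groups}). For example, the orbits of a Bernoulli shift of $F_2$ are those of an action in which every nonidentity element is isomorphic to an irrational rotation. These statements are cases of a theorem about free products (Theorem~\ref{main}). They have no analogue in $\Sym(\Omega)$: if no nonidentity element of $F_2$ has a finite cycle on $\Omega$, then the action is free, and so every element is forced to have infinitely many cycles.

We also obtain the measure-preserving forms of the two classical theorems above. A word takes every value in $G$ if and only if it is not a proper power (Corollary~\ref{words}), and the product of any two aperiodic conjugacy classes contains $G \setminus \{1\}$ (Theorem~\ref{product}).

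\section{Conjugation basics}

All sets and maps will be measurable, and null sets will be ignored. Maps act on the right, and $T^\phi = \phi^{-1}T\phi$, so that $T^\phi$ sends $x\phi$ to $xT\phi$. A map is {\em supported} in $E$ if it fixes every point outside $E$. An {\em action} of a countable group is a homomorphism into $G$, and it is {\em free} if no nonidentity element has fixed points.

For $S,T \in G$ put
$$D(S,T) = \{x : xS \neq xT\}, \qquad d(S,T) = \mu(D(S,T)).$$
Then $d$ is a complete bi-invariant metric on $G$. We also use the coarser {\em weak} topology, in which $\phi_n \to \phi$ if $\mu(B\phi_n \triangle B\phi) \to 0$ for all $B \subseteq X$. It makes $G$ a topological group, and $(\phi_n)$ converges weakly in $G$ as soon as $(B\phi_n)$ and $(B\phi_n^{-1})$ are Cauchy sequences for all $B$ in a dense subset of the measure algebra. For a finite partition $P$ of $X$, let
$$\|\phi\|_P = \mu\{x : x \text{ and } x\phi \text{ lie in different atoms of } P\}.$$
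Clearly $\|\phi\psi\|_P \leq \|\phi\|_P + \|\psi\|_P$ and $\|\phi^{-1}\|_P = \|\phi\|_P \leq d(\phi,1)$, and refining $P$ cannot decrease $\|\phi\|_P$.

\begin{definition}
Let $S,T \in G$. An {\em $S$-interval} of length $n$ is a sequence of distinct points $x, xS, \dots, xS^{n-1}$. A set $D$ is {\em $N$-sparse} for $S$ if $D, DS, \dots, DS^{N-1}$ are pairwise disjoint. We write $S \approx_N T$ if $D(S,T)$ is $N$-sparse for $S$. Finally, for $V \subseteq X$ we put $\partial_S V = \{x \notin V : xS \in V\}$.
\end{definition}

Note that $S \approx_N T$ implies $d(S,T) \leq 1/N$. The {\em full group} of an action consists of the elements of $G$ that move each point within its orbit, and it is closed for $d$. Throughout, $H$ denotes the full group of an ergodic action. The following facts, like those above, are standard (see~\cite{Halmos, Kechris}).

\begin{enumerate}
\item[(F1)] (Rokhlin's lemma.) Let $S$ be aperiodic, $n \geq 1$, and $\eta > 0$. Then some $n$-sparse set for $S$ has measure greater than $(1-\eta)/n$. Also, the orbits of $S$ can be cut measurably into finite intervals of length at least $n$.
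\item[(F2)] Any two sets of equal measure are related by a measure-preserving bijection, which can be taken to be the restriction of an element of $H$.
\end{enumerate}

It follows from (F2) that every $\sigma \in G$ supported in a set $E$ is a weak limit of elements of $H$ supported in $E$. Indeed, given a finite partition of $E$, some such element carries each atom $B$ onto $B\sigma$.

The three lemmas of this section are variants of familiar arguments. The first converts weak approximation into approximation for $d$; compare~\cite{FW}.

\begin{lemma}\label{weak}
Let $T \in G$ be aperiodic, $P$ a finite partition, and $\eta > 0$. Then for every $R$ in some weak neighborhood of $T$ there is $\psi \in G$ with $\|\psi\|_P < \eta$ and $d(R,T^\psi) < \eta$.
\end{lemma}

\begin{proof}
Take $n > 2/\eta$ and an $n$-sparse set $B$ for $T$ with $n\mu(B) > 1 - \eta/2$. Let $B_R$ consist of those $x \in B$ such that, for $0 \leq j < n$, the point $xR^j$ lies in $BT^j$ and in the same atom of $P$ as $xT^j$. As $R \to T$ weakly we have $\mu(B_R) \to \mu(B)$, so we may assume that $n\mu(B_R) > 1-\eta/2$. The rule $xT^j \mapsto xR^j$ ($x \in B_R$, $0 \leq j < n$) is injective and measure-preserving, and hence extends to some $\psi \in G$. Then $\|\psi\|_P < \eta/2$. Moreover, $T^\psi$ agrees with $R$ on $B_RR^j$ for $0 \leq j < n-1$, so $d(R,T^\psi) < \eta/2 + 1/n < \eta$.
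\end{proof}

Fix a sequence $B_1, B_2, \dots$ that is dense in the measure algebra. For $\phi \in G$, let $P_n(\phi)$ be the partition generated by the sets $B_m$ and $B_m\phi$ with $m \leq n$.

\begin{lemma}\label{limit}
Let $S, T, S_n, \phi_n \in G$ satisfy $d(S_n,S) \to 0$, $d(S_n,T^{\phi_n}) \to 0$, and
$$\sum_n \|\phi_n^{-1}\phi_{n+1}\|_{P_n(\phi_n)} < \infty.$$
Then $S$ is conjugate to $T$.
\end{lemma}

\begin{proof}
For $n \geq m$, both $\mu(B_m\phi_{n+1} \triangle B_m\phi_n)$ and $\mu(B_m\phi_{n+1}^{-1} \triangle B_m\phi_n^{-1})$ are at most the $n$th term of the series. Hence $\phi_n$ converges weakly to some $\phi \in G$, and $T^{\phi_n}$ converges weakly to both $T^\phi$ and $S$.
\end{proof}

\begin{lemma}\label{into H}
Every $h \in G$ is conjugate to an element of $H$.
\end{lemma}

\begin{proof}
We may treat separately the unions of the cycles of each length. The union of the cycles of finite length $m$ can be divided into $m$ sets of equal measure, and by (F2) these are permuted cyclically by an element of $H$ of order $m$. This element is conjugate to $h$ on that union.

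On the union of the infinite cycles, which we may take to be $X$, begin with $R_0 = \phi_0 = 1$. Given $R_n \in H$ and $\phi_n$, write $h^{\phi_n} = \sigma R_n$. Approximate $\sigma$ weakly by $\tau \in H$ supported in $D(\sigma,1)$, and put $R_{n+1} = \tau R_n$. For a close enough approximation, Lemma~\ref{weak} gives $\phi_{n+1} = \phi_n\psi$ with $\|\psi\|_{P_n(\phi_n)} < 2^{-n}$ and $d(R_{n+1},h^{\phi_{n+1}}) < 2^{-n}$. Since $d(R_{n+1},R_n) \leq d(R_n,h^{\phi_n})$, the $R_n$ converge in $H$, and Lemma~\ref{limit} applies.
\end{proof}

\section{A realization theorem}

Let $\Gamma = \Lambda * \Delta * F$, where $\Lambda$ and $\Delta$ are countable groups and $F$ is free on a countable set $A_0$. Either of $\Delta$ and $F$ may be trivial.

\begin{definition}
A family $(w_i)_{i \in I}$ in $\Gamma$ is {\em independent} if no $w_i$ is conjugate into $\Lambda$ or $\Delta$, and if an equation $\gamma^{-1}w_i^m\gamma = w_l^n$, with $\gamma \in \Gamma$ and $m \neq 0$, holds only when $i = l$ and $\gamma \in \langle w_i \rangle$.
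\end{definition}

Here is our main result. The family in it may be infinite.

\begin{theorem}\label{main}
Let $\alpha_0$ be a free action of $\, \Gamma$ whose restriction to $\Lambda$ is ergodic. Let $(w_i)_{i \in I}$ be an independent family, let $T_i \in G$ $(i \in I)$ be aperiodic, and let $\epsilon > 0$. Then there is a free action $\alpha$ of $\, \Gamma$ such that
\begin{enumerate}
\item[$(1)$] $\alpha(w_i)$ is conjugate to $T_i$ in $G$, for every $i \in I$;
\item[$(2)$] $\alpha$ and $\alpha_0$ have the same orbits;
\item[$(3)$] their restrictions to $\Lambda$ are equal, and their restrictions to $\Delta$ are conjugate;
\item[$(4)$] $d(\alpha(\gamma),\alpha_0(\gamma)) < \epsilon$ for all $\gamma \in \Delta \cup A_0$.
\end{enumerate}
\end{theorem}

We first draw some consequences. Call an element of a free group a {\em root} if it is not of the form $u^k$ with $k \geq 2$. Every nonidentity element lies in a unique maximal cyclic subgroup, which is generated by a root and is its own normalizer. Hence roots that are pairwise nonconjugate, even after inversion, satisfy the second condition in the definition of independence. For part (2) of the next corollary we need two known theorems.

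\begin{theorem}[Dye~\cite{Dye}]\label{dye}
If $S,T \in G$ are ergodic, then some conjugate of $T$ has the same orbits as $S$.
\end{theorem}

\begin{theorem}[Miller and Tserunyan~\cite{MT}]\label{mt}
Every free ergodic action of a countable free group has the same orbits as a free action of that group in which each member of a given basis is ergodic.
\end{theorem}

(The latter strengthens a theorem of Hjorth~\cite{Hjorth}. It is stated in~\cite{MT} for ergodic treeable equivalence relations of cost $r$, and these include the orbit relations of free ergodic actions of the free group of rank $r$, by~\cite{Gaboriau}.)

\begin{corollary}\label{free groups}
Let $F$ be a countable nonabelian free group, and let $W$ be a set of representatives for its roots up to conjugation and inversion. For each $w \in W$ let $T_w \in G$ be aperiodic.
\begin{enumerate}
\item[$(1)$] There is a free action $\alpha$ of $F$ with $\alpha(w)$ conjugate to $T_w$ for all $w \in W$.
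\item[$(2)$] If $T_b$ is ergodic for some $b \in W$ that belongs to a basis of $F$, then $\alpha$ can be chosen to have the same orbits as any given free ergodic action of $F$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take $\Lambda = \Z$, $\Delta = 1$, and for $\alpha_0$ the Bernoulli shift of the free group $\Gamma = \Z * F$ on $[0,1]^\Gamma$. The retraction $\Gamma \to F$ shows that the elements of $W$ are roots in $\Gamma$, pairwise nonconjugate up to inversion, and not conjugate into $\Lambda$. Apply Theorem~\ref{main} and restrict to $F$.

(2) By Theorem~\ref{mt} we may assume that $b$ acts ergodically. By Theorem~\ref{dye} we may then replace its image with a conjugate of $T_b$ having the same orbits, which affects neither the freeness nor the orbits of the action. Now apply Theorem~\ref{main} with $\Lambda = \langle b \rangle$, $\Delta = 1$, and the family $W \setminus \{b\}$.
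\end{proof}

Every nonidentity element of $F$ is conjugate to a power of some $w \in W$, and it is aperiodic in any free action. So part (1) describes completely how the elements of $F$ can be distributed among the conjugacy classes of $G$ in a free action. By part (2), every free ergodic action of $F$ has the same orbits as one in which all nonidentity elements are Bernoulli, and as one in which they are all isomorphic to irrational rotations. The entropies of the elements of $W$ can likewise be any values in $[0,\infty]$.

\begin{corollary}\label{words}
Let $w$ be an element of the free group on $x_1, \dots, x_r$. Then every element of $G$ has the form $w(g_1, \dots, g_r)$, with $g_1, \dots, g_r \in G$, if and only if $w$ is a root.
\end{corollary}

\begin{proof}
We may assume that $r \geq 2$. Let $w$ be a root and $h \in G$. It suffices to represent $h$ separately on the union of its infinite cycles and on the union $X_m$ of its cycles of each finite length $m$. As the values of $w$ form a union of conjugacy classes, the first case is covered by Corollary~\ref{free groups}(1).

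For the second, we claim that $w$ has order exactly $m$ in some finite quotient. Taking direct products, we may suppose that $m = p^e$ with $p$ prime. Free groups are residually finite $p$-groups, so $w$ has order at least $p^e$ in some finite $p$-quotient. Factoring out a central subgroup of order $p$ divides this order by at most $p$, and repeating the step proves the claim. Now let the finite quotient act freely on $X_m$. All cycles of $w$ have length $m$, so $w$ acts by a conjugate of the restriction of $h$.

Conversely, let $w = u^k$ with $k \geq 2$, and let $h$ be ergodic with an eigenfunction $\xi$ of eigenvalue $e^{2\pi i/k}$; the $k$-adic odometer will do. If $h = v^k$, then $v$ commutes with $h$, so $\xi$ is an eigenfunction of $v$, with eigenvalue $\lambda$, say. The function $\xi^k$ is $h$-invariant and hence constant, which gives $\lambda^k = 1$. But $\lambda^k = e^{2\pi i/k}$, a contradiction.
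\end{proof}

Applied to $x$, $y$, $xy$, Corollary~\ref{free groups} shows that the product of two aperiodic classes contains every aperiodic element. The proof of Theorem~\ref{main} also yields the whole product.

\begin{theorem}\label{product}
Let $f,g \in G$ be aperiodic, and let $h \in G$. Then $h = afa^{-1}bgb^{-1}$ for some $a,b \in G$ if and only if $h \neq 1$ or $g$ is conjugate to $f^{-1}$.
\end{theorem}

Thus an aperiodic class has square $G$ exactly when it is closed under inversion, and any three aperiodic classes have product $G$. In contrast with Droste's theorem, it would not suffice for $g$ to have infinite cycles on a set of positive measure. Suppose that $f$ is aperiodic and that the cycles of $g$ of length $m$ fill a set of measure $p > 0$. Each such cycle of $bgb^{-1}$ contains a point where this map differs from $af^{-1}a^{-1}$, and so $d(afa^{-1}bgb^{-1},1) \geq p/m$.

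\section{The plan}

Both theorems are proved by successive approximation. At each stage the value of every word under consideration agrees with a conjugate of its target, except at errors that are at least $N$ steps apart along its orbits. We improve $N$ to $16N$, changing the letters and the conjugating maps by at most a negative power of $N$.

An error can be corrected by changing the value of a letter at one point. The difficulty is that this creates a new error for each other occurrence of the letter, in each of the words. However, errors confined to a small set $V$ made of long intervals can be spaced out cheaply by a conjugation, no matter how densely they fill $V$. We therefore choose such a set at random for each word, and slide the old errors along their orbits to places where every side effect of a correction falls in these sets. Such places are frequent because orbits of independent words do not run together for long.

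Section~\ref{errors} gives the two conjugations, and Section~\ref{private} finds the places. Section~\ref{construction} makes the corrections using elements of $H$, a form of the edge sliding of~\cite{Gaboriau, MT} that keeps the action free and its orbits unchanged. Section~\ref{final} passes to the limit.

\section{Spacing and sliding errors}\label{errors}

The first lemma is in the spirit of Alpern's tower theorem~\cite{Alpern}. It is important for us that the bound is linear in $N$.

\begin{lemma}\label{spacing}
Let $S,T \in G$ be aperiodic, let $V \supseteq D(S,T)$, and let $N \geq 1$. Then there is $\phi \in G$ with $S \approx_N T^\phi$ and
$$d(\phi,1) \leq \mu(V) + 9N\mu(\partial_S V).$$
\end{lemma}

\begin{proof}
By an $S$-component of a set we mean a maximal run of consecutive points of an $S$-orbit within the set. By Poincar\'e recurrence, each component is a finite interval or a whole orbit. The set $X \setminus V$ has the same components for $S$ as for $T$, and the finite ones end at the points of $\partial_S V$. Form $U$ by adding to $V$ all those finite components of length less than $9N$, and the last $8N$ points of every other finite component. Then $\mu(U) \leq \mu(V) + 9N\mu(\partial_S V)$, and all components of $X \setminus U$ have length at least $N$. A finite component of $U$, for either $S$ or $T$, is preceded by a point outside $U$. It therefore begins with one of the added runs of $8N$ points.

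We now cut $U$ into $S$-intervals. By the {\em number} of intervals in a disjoint family we mean the measure of the set of their first points. First cut $U$ into intervals with lengths in $[8N,16N)$, using (F1) on whole orbits. Their number lies between $\nu/2$ and $\nu$, where $\nu = \mu(U)/(8N)$. Bisecting some of them, we obtain exactly $\nu$ intervals, all of length at least $4N$.

For each $\ell$, divide the intervals of length $\ell$ into $N$ families of equal number, indexed by the integers $p \in [N,2N)$. Cut each interval of family $p$ into a piece of length $p$, a piece of length $q \in [N,2N)$ with $q \equiv \ell - p \pmod N$, and pieces of length $N$. For fixed $\ell$ the map $p \mapsto q$ is a bijection. Hence the number of pieces of any given length in $(N,2N)$ is $2\nu/N$, and the number of pieces of length $N$ is then determined by $\mu(U)$.

Cut $U$ into $T$-intervals in the same way. The numbers of pieces of each length agree, so by (F2) some $\phi \in G$ supported in $U$ carries each $T$-piece onto an $S$-piece, preserving order. Then $T^\phi$ and $S$ can differ only at the last points of the $S$-pieces and of the finite components of $X \setminus U$. These are disjoint $S$-intervals of length at least $N$, and so $S \approx_N T^\phi$.
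\end{proof}

Taking $V = X$, we see that for any aperiodic $S,T$ and any $N$ there is $\phi$ with $S \approx_N T^\phi$.

\begin{lemma}\label{involutions}
Let $\sigma \in G$ be supported in $D$, and let $\eta > 0$. Then there are $\sigma', \sigma'' \in G$, of order at most $2$ and supported in $D$, with $d(\sigma,\sigma'\sigma'') < \eta$.
\end{lemma}

\begin{proof}
Cut the infinite cycles of $\sigma$ into intervals of length greater than $1/\eta$, and close each into a finite cycle. This changes $\sigma$ by less than $\eta$. Choose a base point in each cycle measurably, and write the rotation $j \mapsto j+1$ as $j \mapsto -j$ followed by $j \mapsto 1-j$.
\end{proof}

The next lemma allows the factors of a correction to be applied at different times.

\begin{lemma}\label{sliding}
Let $D$ be $n$-sparse for $S \in G$, let $\pi_0, \dots, \pi_{n-1} \in G$ be supported in $D$, and put $\pi = \pi_0 \cdots \pi_{n-1}$. Let $\tau$ send $xS^j$ to $x\pi_jS^j$, for $x \in D$ and $0 \leq j < n$, and fix all other points. Then $\tau S = (\pi S)^\phi$ for some $\phi \in G$ with $d(\phi,1) \leq n\mu(D)$.
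\end{lemma}

\begin{proof}
For $x \in D$ and $1 \leq j \leq n$ we have
$$x(\pi S)^j = x\pi S^j \quad \text{and} \quad x(\tau S)^j = x\pi_0 \cdots \pi_{j-1}S^j.$$
Let $\phi$ send the first of these points to the second for $1 \leq j < n$, and fix all points outside $U = DS \cup \dots \cup DS^{n-1}$. For $j = n$ the two points coincide and lie outside $U$. On the complement of $D \cup U$, both $\pi S$ and $\tau S$ agree with $S$ and take values outside $U$. Hence $(\pi S)\phi = \phi(\tau S)$ everywhere.
\end{proof}

\section{Private points}\label{private}

Let $A$ be a countable set of letters. In this section and the next, a {\em word} is a formal expression
$$w = t_1^{e_1}c_1t_2^{e_2}c_2 \cdots t_n^{e_n}c_n \qquad (n \geq 1,\ t_p \in A,\ e_p = \pm 1,\ c_p \in G)$$
with $e_1 = 1$. An {\em assignment} is a map $\rho : A \to G$, and it gives a value in $G$ to each word and to each of its initial segments. We think of a pair $(x,t) \in X \times A$ as an edge from $x$ to $x\rho(t)$.

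Fix words $w_1, \dots, w_k$, having $C$ occurrences of letters in all, and an assignment $\rho$. Put $S_i = \rho(w_i)$, and let $a_i$ be the first letter of $w_i$. Let $u_{l,p}$ be the initial segment of $w_l$ that stops just before its $p$th letter if that letter has exponent $1$, and just after it if the exponent is $-1$. If this letter is $t$, then the $p$th edge crossed in computing $yS_l$ is $(y\rho(u_{l,p}),t)$.

\begin{definition}
Let $O_i$ be the set of pairs $(l,p) \neq (i,1)$ such that the $p$th letter of $w_l$ is $a_i$, with either exponent. The {\em companions} of $(i,x)$ are the pairs $(l, x\rho(u_{l,p})^{-1})$ with $(l,p) \in O_i$. Given sets $V_1, \dots, V_k$, we call $x$ {\em $i$-private} if $x \notin V_i$, while $y \in V_l$ for every companion $(l,y)$ of $(i,x)$.
\end{definition}

Thus the edge $(x,a_i)$ is the first one crossed in computing $xS_i$, and the companions record all its other uses. If $a_i = a_l$ with $i \neq l$, then $(i,x)$ is a companion of $(l,x)$. In that case every $l$-private point lies in $V_i$, and so it is not $i$-private.

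\begin{lemma}\label{rewire}
Given $V_1, \dots, V_k$, let each $\tau_i \in G$ be supported in a set $E_i$ of $i$-private points, and define
$$\rho'(t) = \Big(\prod_{i \,:\, a_i = t} \tau_i\Big)\rho(t) \qquad (t \in A).$$
Then $\rho'(w_l)$ agrees with $\tau_lS_l$ outside $V_l$, for each $l$.
\end{lemma}

\begin{proof}
The factors in each product have disjoint supports. Call the edges $(x,a_i)$ with $x \in E_i$ {\em special}; all other edges have the same endpoints for $\rho'$ as for $\rho$. Let $y \notin V_l$. If the $p$th edge crossed in computing $yS_l$ is $(x,a_i)$ with $x \in E_i$, then $(l,p) = (i,1)$, since otherwise $(l,y)$ would be a companion of $(i,x)$. Taking $p = 1$, we get $y\rho'(a_l) = y\tau_l\rho(a_l)$. Now $y\tau_l$ also lies outside $V_l$, so no edge after the first in the computation of $y\tau_lS_l$ is special. Hence $y\rho'(w_l) = y\tau_lS_l$.
\end{proof}

The following condition ensures a supply of private points.

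\begin{definition}
The assignment $\rho$ is {\em $K$-thin} if every $S_l$ is aperiodic and, for all $i$, all $(l,p) \in O_i$, and almost all $x$, no $S_l$-orbit contains $xS_i^j\rho(u_{l,p})^{-1}$ for more than $K$ values of $j \in \Z$.
\end{definition}

Given a positive integer $N$, we put
$$L = \lfloor \sqrt{N} \rfloor, \qquad \theta = N^{-1/(16C)}, \qquad \delta = 11C\theta/N.$$

\begin{lemma}\label{random}
Let $N$ be sufficiently large in terms of $C$. Suppose that $\rho$ is $K$-thin with $1 \leq K \leq N^{1/4}$, and that $S_i \approx_N T_i$ for $1 \leq i \leq k$. Then there are sets $V_i, E_i$ and maps $\tau_i^*, \phi_i \in G$ such that, for each $i$,
\begin{enumerate}
\item[$(1)$] $\mu(V_i) \leq N\delta$ and $\mu(\partial_{S_i}V_i) \leq \delta$;
\item[$(2)$] $\tau_i^*$ is supported in $E_i$, all points of $E_i$ are $i$-private, and $\mu(E_i) \leq 2/N$;
\item[$(3)$] an $S_i$-interval of length at most $L$ that contains a point of $E_i$ contains no other point of $E_i \cup V_i$;
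\item[$(4)$] $d(\phi_i,1) \leq 5L/N$ and $d(\tau_i^*S_i, T_i^{\phi_i}) \leq 2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $5L \leq N$. The map $\sigma_i = T_iS_i^{-1}$ is supported in the $N$-sparse set $D_i = D(S_i,T_i)$. Choose $\sigma_i', \sigma_i''$ for it by Lemma~\ref{involutions}, with $\eta = \delta$. The {\em track} of $x \in D_i$ is the interval $x, xS_i, \dots, xS_i^{5L-1}$. For fixed $i$ the tracks are disjoint.

We shall choose sets $Z_l$ and take $V_l = \bigcup_{0 \leq m < N} Z_lS_l^m$. Call a transposition $\{x,x'\}$ of $\sigma_i'$ {\em successful} if
\begin{enumerate}
\item[(a)] the tracks of $x$ and $x'$ miss $V_i$, and
\item[(b)] for some integer $j \in [L,2L)$, every companion $(l,y)$ of $(i,xS_i^j)$ or of $(i,x'S_i^j)$ has $y \in V_l$.
\end{enumerate}
The least such $j$ is its {\em time}. For transpositions of $\sigma_i''$ make the same definitions with $[3L,4L)$ in place of $[L,2L)$.

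There is a finite set $M \subseteq G$ such that the success of a transposition containing $x$ depends only on which of the points $xg$ ($g \in M$) lie in which sets $Z_l$. A Borel graph of bounded degree has a Borel proper coloring with finitely many colors~\cite{KST}. We can therefore color $X$ so that $xg$ and $xg'$ have different colors whenever $g,g' \in M$ and $xg \neq xg'$. Put each color class into each $Z_l$ independently with probability $\theta/N$. (This way of imitating independent choices at all points is a device of Ab\'ert and Weiss~\cite{AW}.) For a fixed transposition, the relevant events $z \in Z_l$ are then independent for distinct pairs $(l,z)$.

Let us estimate the probability that a given transposition fails. A track meets $V_i$ with probability at most $(N+5L)\theta/N \leq 2\theta$, so (a) fails with probability at most $4\theta$. Since $S_l$ is aperiodic, each companion $(l,y)$ has $y \in V_l$ with probability $1 - (1-\theta/N)^N \geq \theta/2$. Increasing events in independent variables are positively correlated~\cite{Harris}, so any given $j$ works in (b) with probability at least $(\theta/2)^{2C}$.

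Say that $j$ and $j'$ {\em conflict} if they give rise to companions $(l,y)$ and $(l,y')$ with $y$ and $y'$ in the same $S_l$-orbit. Each $j$ gives fewer than $2C$ companions, and by thinness a given $S_l$-orbit occurs for at most $2CK$ values of $j$. So we can greedily select at least $L/(4C^2K)$ values of $j$ in the relevant range, no two of which conflict. The corresponding events are independent. Hence (b) fails with probability at most
$$\exp\Big(-\frac{(\theta/2)^{2C}L}{4C^2K}\Big) \leq \exp\Big(-\frac{N^{1/8}}{8C^24^C}\Big) \leq \theta,$$
for large $N$.

Let $F_i'$ and $F_i''$ be the unions of the unsuccessful transpositions of $\sigma_i'$ and $\sigma_i''$. By Fubini's theorem, each has expected measure at most $5\theta\mu(D_i) \leq 5\theta/N$. Also, $Z_i$ has expected measure $\theta/N$. As $k \leq C$, we can fix an outcome for which
$$\sum_i \big(\mu(Z_i) + \mu(F_i') + \mu(F_i'')\big) \leq \delta.$$
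This gives (1), because $(\partial_{S_i}V_i)S_i \subseteq Z_i$.

Now fix $i$. For $0 \leq j < 5L$, let $\pi_j$ consist of the successful transpositions with time $j$. Then $\pi = \pi_0 \cdots \pi_{5L-1}$ is the product of $\sigma_i'$ and $\sigma_i''$ with their unsuccessful transpositions deleted, so
$$d(\pi S_i, T_i) = d(\pi,\sigma_i) \leq \mu(F_i') + \mu(F_i'') + \delta \leq 2\delta.$$
Lemma~\ref{sliding} provides maps $\tau_i^*$ and $\phi_i$ satisfying (4). Let $E_i$ be the set of points moved by $\tau_i^*$. These points are $i$-private, by (a) and (b). They lie on tracks that miss $V_i$, and each track has at most one of them at a position in $[L,2L)$, at most one in $[3L,4L)$, and no others. This proves (2) and (3).
\end{proof}

\section{The main construction}\label{construction}

Fix an assignment $\rho_0$, and let $\A$ be the set of assignments $\rho$ with $\rho(t) \in H\rho_0(t)$ for all $t \in A$. We keep the words $w_1, \dots, w_k$ and the number $C$ from the previous section.

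\begin{proposition}\label{step}
There is a number $N(C)$ with the following property. Suppose that all the words $w_i$ have aperiodic values under every assignment in $\A$. Let $N \geq N(C)$, let $\rho \in \A$ be $K$-thin with $1 \leq K \leq N^{1/4}$, and let $T_1, \dots, T_k$ be aperiodic with $\rho(w_i) \approx_N T_i$. Then for every finite partition $P$ there are $\rho' \in \A$ and $\omega_1, \dots, \omega_k \in G$ such that
\begin{enumerate}
\item[$(1)$] $\rho'(w_i) \approx_{16N} T_i^{\omega_i}$ for each $i$;
\item[$(2)$] $\|\omega_i\|_P \leq N^{-1/(20C)}$ for each $i$;
\item[$(3)$] $\sum_{t \in A} d(\rho(t),\rho'(t)) \leq 2C/N$;
\item[$(4)$] if all the words begin with the same letter $t$, then a sequence of at most $\sqrt{N}$ points that is a $\rho(w_i)$-interval for every $i$ contains at most one point of $D(\rho(t),\rho'(t))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S_i = \rho(w_i)$, and take $V_i$, $E_i$, $\tau_i^*$, $\phi_i$ from Lemma~\ref{random}. Write $T_i^{\phi_i} = \kappa_i\tau_i^*S_i$, so that $d(\kappa_i,1) \leq 2\delta$. Choose $\tau_i \in H$, supported in $E_i$, and weakly so close to $\tau_i^*$ that Lemma~\ref{weak} applies to $T = T_i^{\phi_i}$ and $R = \kappa_i\tau_iS_i$, with $\eta = \delta$. We obtain $\psi_i$ with $\|\psi_i\|_P < \delta$ such that the set
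$$Q_i = D(\tau_iS_i, T_i^{\phi_i\psi_i})$$
has measure at most $3\delta$.

Define $\rho'$ from the maps $\tau_i$ as in Lemma~\ref{rewire}. Then $\rho' \in \A$, and (3) holds because $\mu(E_i) \leq 2/N$. In the situation of (4), we have $D(\rho(t),\rho'(t)) \subseteq \bigcup_i E_i$, and $E_l \subseteq V_i$ for $l \neq i$. So (4) follows from Lemma~\ref{random}(3).

By Lemma~\ref{rewire}, the aperiodic maps $S_i' = \rho'(w_i)$ and $T_i^{\phi_i\psi_i}$ agree outside $U_i = V_i \cup Q_i$, and $\mu(U_i) \leq 4N\delta$. Let $y \in \partial_{S_i'}U_i$. Then $y\tau_i \notin V_i$ and $yS_i' = y\tau_iS_i$, so either $yS_i' \in Q_i$ or $y\tau_i \in \partial_{S_i}V_i$. Hence $\mu(\partial_{S_i'}U_i) \leq 4\delta$. Lemma~\ref{spacing}, with $16N$ in place of $N$, now gives $\chi_i \in G$ such that $\omega_i = \phi_i\psi_i\chi_i$ satisfies (1) and
$$d(\chi_i,1) \leq 4N\delta + 9 \cdot 16N \cdot 4\delta = 580N\delta.$$
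Finally,
$$\|\omega_i\|_P \leq 5L/N + \delta + 580N\delta \leq 5N^{-1/2} + 6391\,CN^{-1/(16C)},$$
which implies (2) when $N$ is large in terms of $C$.
\end{proof}

\section{Putting it all together}\label{final}

Let $\alpha_0$ be a free action of $\Gamma = \Lambda * \Delta * F$ whose restriction to $\Lambda$ is ergodic, and let $H$ be the full group of that restriction. Take $A = A_0 \cup \{s\}$, where $s$ is a new letter. Put $\rho_0(t) = \alpha_0(t)$ for $t \in A_0$ and $\rho_0(s) = 1$, and define $\A$ as before. Each $\rho \in \A$ determines an action $\alpha_\rho$ of $\Gamma$. It agrees with $\alpha_0$ on $\Lambda$, sends $t \in A_0$ to $\rho(t)$, and sends $\gamma \in \Delta$ to $\rho(s)\alpha_0(\gamma)\rho(s)^{-1}$.

A {\em syllable} is an element $t^{\pm 1}$ with $t \in A_0$, or a nonidentity element of $\Lambda$ or $\Delta$. A product of syllables is {\em reduced} if no two neighbors are mutually inverse, both in $\Lambda$, or both in $\Delta$. Every element of $\Gamma$ is a reduced product in exactly one way.

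We associate to $\rho$ a directed graph $\T_\rho$. It has one vertex for each $\alpha_0(\Lambda)$-orbit and one for each $\alpha_0(\Delta)$-orbit, and its set of edges is $X \times A$. The edge $(x,t)$ begins at the $\Lambda$-orbit of $x$. It ends at the $\Lambda$-orbit of $x\rho(t)$ if $t \in A_0$, and at the $\Delta$-orbit of $x\rho(s)$ if $t = s$.

\begin{lemma}\label{forest}
For every $\rho \in \A$ the graph $\T_\rho$ is a forest, and $\alpha_\rho$ is a free action with the same orbits as $\alpha_0$.
\end{lemma}

\begin{proof}
Applying a reduced product $\gamma$ to a point $x$ traces a walk in $\T_\rho$ from the $\Lambda$-orbit of $x$ to that of $x\alpha_\rho(\gamma)$. A syllable $t^{\pm 1}$ crosses one edge, a syllable in $\Delta$ crosses two $s$-edges, and a syllable in $\Lambda$ crosses none. Since $\Lambda$ and $\Delta$ act freely, the walk never backtracks. Conversely, every walk without backtracking from the $\Lambda$-orbit of $x$ to that of $y$ comes from a reduced product taking $x$ to $y$. So $\alpha_\rho$ is free exactly when $\T_\rho$ is a forest, and two points are in the same $\alpha_\rho$-orbit exactly when their $\Lambda$-orbits are connected in $\T_\rho$.

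Now write $\rho(t) = \tau_t\rho_0(t)$ with $\tau_t \in H$. The edge $(x,t)$ of $\T_\rho$ has the same endpoints as the edge $(x\tau_t,t)$ of $\T_{\rho_0}$. Hence the two graphs are isomorphic by a map fixing all vertices. As $\alpha_{\rho_0} = \alpha_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $I$ is nonempty, and list the family as $w_1, w_2, \dots$. We are free to conjugate any $w_i$, and to invert it together with $T_i$. Since $w_i$ is not conjugate into $\Lambda$ or $\Delta$, we may therefore assume that it is a product of syllables for which $w_iw_i$ is reduced as written, and that its first syllable lies in $A_0$ or in $\Delta$. Replace each syllable $\gamma \in \Lambda$ by $\alpha_0(\gamma)$ and each syllable $\gamma \in \Delta$ by $s\alpha_0(\gamma)s^{-1}$. This turns $w_i$ into a word in the sense of Section~\ref{private}, with $\rho(w_i) = \alpha_\rho(w_i)$. For $\rho \in \A$ this value is aperiodic, by Lemma~\ref{forest}.

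We claim that every $\rho \in \A$ is $1$-thin for $w_1, \dots, w_k$, for each $k$. Let $(l,p) \in O_i$. Then $\rho(u_{l,p}) = \alpha_\rho(u)$, where $u$ is an initial product of syllables of $w_l$. Suppose that the points $x\alpha_\rho(w_i^ju^{-1})$ lie in one $\alpha_\rho(w_l)$-orbit for two values of $j$. By freeness, $uw_i^mu^{-1} \in \langle w_l \rangle$ for some $m \neq 0$. Independence gives $l = i$ and $u \in \langle w_i \rangle$. Now $p \neq 1$, so $u$ is not empty. Nor is $u$ all of $w_i$, for then $w_i$ would begin with some $t$ and end with $t^{-1}$, or would begin and end in $\Delta$, and $w_iw_i$ would not be reduced. But the number of syllables in a power of $w_i$ is a multiple of the number in $w_i$. This contradiction proves the claim.

Let $C_k$ be the number of occurrences of letters in $w_1, \dots, w_k$, and put $N_n = 16^n$. Choose $n_1 < n_2 < \cdots$, one for each word, so that $N_{n_k} \geq N(C_k)$ and
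\begin{equation}\label{sum}
\sum_{n \geq n_k} \big(N_n^{-1/(20C_k)} + 2C_k/N_n\big) < 2^{-k-1}\epsilon.
\end{equation}
For $n \geq n_1$ let $k(n)$ be the largest $k$ with $n_k \leq n$. We construct $\rho_n \in \A$ and $\phi_{i,n} \in G$ such that
\begin{equation}\label{state}
\rho_n(w_i) \approx_{N_n} T_i^{\phi_{i,n}} \qquad (i \leq k(n)).
\end{equation}
Start with $\rho_{n_1} = \rho_0$. When a word $w_i$ first appears, at $n = n_i$, Lemma~\ref{spacing} with $V = X$ supplies $\phi_{i,n}$. To pass from $n$ to $n+1$, apply Proposition~\ref{step} to the first $k(n)$ words and the maps $T_i^{\phi_{i,n}}$. Here we take $N = N_n$ and $K = 1$, and $P$ is the common refinement of the partitions $P_n(\phi_{i,n})$. Put $\rho_{n+1} = \rho'$ and $\phi_{i,n+1} = \phi_{i,n}\omega_i$.

By (\ref{sum}) and Proposition~\ref{step}(3), each sequence $\rho_n(t)$ converges for $d$ to some $\rho(t)$ within $\epsilon/2$ of $\rho_0(t)$. As $H$ is closed, $\rho \in \A$. Thus $\alpha = \alpha_\rho$ is free and satisfies conditions (2)--(4) of the theorem, by its definition and Lemma~\ref{forest}. For each $i$ we have $d(\rho_n(w_i),\alpha(w_i)) \to 0$, and $d(\rho_n(w_i),T_i^{\phi_{i,n}}) \to 0$ by (\ref{state}). The series in Lemma~\ref{limit} converges, by (\ref{sum}) and Proposition~\ref{step}(2). Hence $\alpha(w_i)$ is conjugate to $T_i$.
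\end{proof}

\begin{proof}[Proof of Theorem~\ref{product}]
The case $h = 1$ is clear, so suppose that $Y = D(h,1)$ has positive measure. Use the setting of this section with $\Lambda = \Z$, $\Delta = 1$, $A_0 = \{t\}$, and $\alpha_0$ a Bernoulli shift. By Lemma~\ref{into H} we may assume that $h \in H$. Consider the two words $t$ and $th$, for which $C = 2$. It is enough to find $R = \rho(t)$ with $R$ conjugate to $f^{-1}$ and $Rh$ conjugate to $g$, because $h = R^{-1}(Rh)$.

Let $\rho \in \A$ and $R = \rho(t)$. As $x$ runs along an orbit of $R$, the edges $(x,t)$ form a directed path in the forest $\T_\rho$. The same holds for an orbit of $Rh$, since $h$ preserves the $\Lambda$-orbits. A directed path in a forest repeats no edge, so $R$ and $Rh$ are aperiodic.

Say that $R$ has {\em gaps at most $K$} if every $R$-interval of length $K$ meets $Y$. We claim that $\rho$ is then $K$-thin. Here $(1,x)$ and $(2,x)$ are each other's only companions, so we must show that an $R$-orbit and an $Rh$-orbit share at most $K$ points. The edges common to two paths in a forest are consecutive on both. If $x$ and $y$ are consecutive common points, then $y = xR = xRh$, so $y \notin Y$. Hence all common points other than a first one lie outside $Y$, and there are at most $K$ in all.

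Choose an integer $K \geq 1/\mu(Y)$, and divide $X$ into sets $X_j$ ($j \in \Z/K\Z$) of equal measure with $X_0 \subseteq Y$. By (F2) there is $\tau \in H$ with $X_j\tau = X_{j+1}\rho_0(t)^{-1}$ for all $j$. Then $R = \tau\rho_0(t)$ has gaps at most $K$. Take $N \geq \max\{N(2),K^4\}$. By Lemma~\ref{spacing} there are conjugates $T_1$ of $f^{-1}$ and $T_2$ of $g$ with $R \approx_N T_1$ and $Rh \approx_N T_2$. So Proposition~\ref{step} applies, and gives $R' = \rho'(t)$.

Let us check that $R'$ has gaps at most $2K$. Cut the $R$-orbits into {\em blocks}, starting a new block at each point of $Y$. A block has length at most $K$ and is an interval for both $R$ and $Rh$. By Proposition~\ref{step}(4), it contains at most one point of $E = D(R,R')$. Moreover, $R'$ sends each point of $E$ to $zR$ for some $z \in E$, and no point of $E$ follows $z$ in its block. Hence an $R'$-interval that misses $Y$ is made of parts of at most two blocks, and has length at most $2K-2$.

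Since $2K \leq (16N)^{1/4}$, the step can be repeated indefinitely, with parameters $16^nN$ and $2^nK$ at stage $n$. Choose the partitions as in the proof of Theorem~\ref{main}. The bounds in Proposition~\ref{step}(2) and (3) are summable over $n$, so the values of $t$ converge for $d$ to some $R_\infty$. By Lemma~\ref{limit}, $R_\infty$ is conjugate to $f^{-1}$ and $R_\infty h$ is conjugate to $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M.~Ab\'ert and B.~Weiss, {\it Bernoulli actions are weakly contained in any free action,} Ergodic Theory Dynam. Systems {\bf 33} (2013), 323--333.

\bibitem{Alpern} S.~Alpern, {\it Return times and conjugates of an antiperiodic transformation,} Ergodic Theory Dynam. Systems {\bf 1} (1981), 135--143.

\bibitem{Bowen} L.~Bowen, {\it Weak density of orbit equivalence classes of free group actions,} Groups Geom. Dyn. {\bf 9} (2015), 811--830.

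\bibitem{DM} R.~Dougherty and J.~Mycielski, {\it Representations of infinite permutations by words (II),} Proc. Amer. Math. Soc. {\bf 127} (1999), 2233--2243.

\bibitem{Dye} H.~A.~Dye, {\it On groups of measure preserving transformations I,} Amer. J. Math. {\bf 81} (1959), 119--159.

\bibitem{Fathi} A.~Fathi, {\it Le groupe des transformations de $[0,1]$ qui pr\'eservent la mesure de Lebesgue est un groupe simple,} Israel J. Math. {\bf 29} (1978), 302--308.

\bibitem{FRW} M.~Foreman, D.~J.~Rudolph, and B.~Weiss, {\it The conjugacy problem in ergodic theory,} Ann. of Math. {\bf 173} (2011), 1529--1586.

\bibitem{FW} M.~Foreman and B.~Weiss, {\it An anti-classification theorem for ergodic measure preserving transformations,} J. Eur. Math. Soc. {\bf 6} (2004), 277--292.

\bibitem{Gaboriau} D.~Gaboriau, {\it Co\^ut des relations d'\'equivalence et des groupes,} Invent. Math. {\bf 139} (2000), 41--98.

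\bibitem{Halmos} P.~R.~Halmos, {\it Lectures on Ergodic Theory,} Mathematical Society of Japan, 1956.

\bibitem{Harris} T.~E.~Harris, {\it A lower bound for the critical probability in a certain percolation process,} Proc. Cambridge Philos. Soc. {\bf 56} (1960), 13--20.

\bibitem{Hjorth} G.~Hjorth, {\it A lemma for cost attained,} Ann. Pure Appl. Logic {\bf 143} (2006), 87--102.

\bibitem{Kechris} A.~S.~Kechris, {\it Global Aspects of Ergodic Group Actions,} American Mathematical Society, 2010.

\bibitem{KST} A.~S.~Kechris, S.~Solecki, and S.~Todorcevic, {\it Borel chromatic numbers,} Adv. Math. {\bf 141} (1999), 1--44.

\bibitem{Mesyan} Z.~Mesyan, {\it Conjugation of injections by permutations,} arXiv:1003.2027 (2010).

\bibitem{Miller} B.~D.~Miller, {\it Full groups, classification, and equivalence relations,} Ph.D. thesis, University of California, Berkeley, 2004.

\bibitem{MT} B.~D.~Miller and A.~Tserunyan, {\it Edge sliding and ergodic hyperfinite decomposition,} arXiv:1704.06019 (2017).

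\bibitem{Moran} G.~Moran, {\it Conjugacy classes whose square is an infinite symmetric group,} Trans. Amer. Math. Soc. {\bf 316} (1989), 493--522.

\bibitem{Ore} O.~Ore, {\it Some remarks on commutators,} Proc. Amer. Math. Soc. {\bf 2} (1951), 307--314.

\bibitem{Ry85} V.~V.~Ryzhikov, {\it Representation of transformations preserving the Lebesgue measure in the form of a product of periodic transformations,} Mat. Zametki {\bf 38} (1985), 860--865.

\bibitem{Ry93} V.~V.~Ryzhikov, {\it Factorization of an automorphism of a complete Boolean algebra into a product of three involutions,} Mat. Zametki {\bf 54} (1993), no.~2, 79--84.

\bibitem{Silberger} D.~M.~Silberger, {\it Are primitive words universal for infinite symmetric groups?,} Trans. Amer. Math. Soc. {\bf 276} (1983), 841--852.

\end{thebibliography}

\end{document}
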